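\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\ep}{\mathbf{e}_p}
\newcommand{\bh}{\mathbf{h}}

\begin{document}

\title[Equidistribution of factorials]{Equidistribution of factorials modulo almost all primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\bfseries R\'esum\'e\end{center}
{\small Nous montrons que, pour presque tout nombre premier $p$, la suite $n!\,(\bmod\,p)$ est \'equir\'epartie, que toute classe modulo $p$ est somme de $129$ factorielles, et que le nombre de classes \'evit\'ees d\'epasse une puissance de $p$. Nous utilisons le demi-plan sans z\'ero r\'ecemment obtenu pour les fonctions z\^eta de Dedekind.\par}

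\bigskip
\begin{center}\bfseries Abstract\end{center}
{\small We show that the sequence $n!\,(\bmod\,p)$ is equidistributed for almost all primes $p$, with a power saving in the exponential sums $\sum_n\exp(2\pi i\,a\,n!/p)$ that is uniform in $a\not\equiv0$. For almost all $p$, every residue class is a sum of $129$ factorials. These results answer two questions of Garaev, Luca and Shparlinski outside a set of $O(x^{1-\delta})$ primes $p\le x$. We also show that the factorials miss at least $p^{\delta}$ classes for almost all $p$. The proofs combine an irreducibility criterion for sums of rising factorials with the zero-free half-plane for Dedekind zeta functions recently obtained by Cureton and Thorner.\par}

\section{Introduction}

For a prime $p$, write $\ep(z)=\exp(2\pi iz/p)$. For integers $0\le H<H+N<p$, put
\[
S_p(a;H,N)=\sum_{H<n\le H+N}\ep(a\,n!).
\]
As in \cite{KM}, $V(0,p-1)$ is the number of residue classes occupied by $1!,\dots,(p-1)!$. The factorials are expected to behave like random residues, apart from the symmetry that comes from Wilson's theorem. In particular, it is conjectured that $V(0,p-1)\sim(1-1/e)p$; see \cite[F11]{Guy}. The known lower bounds are much smaller. Grebennikov, Sagdeev, Semchankau and Vasilevskii \cite{GSSV} obtained $(\sqrt2+o(1))\sqrt p$, and Hu \cite{Hu} recently reached the exponent $8/15$.

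A basic test of randomness is whether the fractions $\{n!/p\}$ are equidistributed. Garaev, Luca and Shparlinski estimated multiplicative character sums with $n!$ in \cite{GLS1}, and double exponential sums with $m!\,n!$ in \cite{GLS2}. At the end of \cite{GLS2} they singled out two problems. The first is to find any nontrivial bound for the single sums $S_p(a;H,N)$. The second is the Waring-type congruence
\begin{equation}\label{waring}
n_1!+\dots+n_\ell!\equiv\lambda\pmod p
\end{equation}
with a fixed number $\ell$ of summands. In \cite{GLS3} they solved \eqref{waring} with $\ell\ll(\log p)^3\log\log p$. Both problems were restated as open by Garaev and Pardo \cite{GP}. We know of no earlier solution of either for an infinite set of primes, even under the Generalized Riemann Hypothesis (GRH).

We solve both problems for almost all primes. For all but $O(x^{399/400})$ primes $p\le x$, we prove that
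\begin{equation}\label{headline}
\max_{p\,\nmid\,a}\ \Bigl|\sum_{n=1}^{p-1}\ep(a\,n!)\Bigr|\le p^{1-1/20000}.
\end{equation}
For almost all $p$ we also obtain equidistribution in every range $H<n\le H+N$ with $N\ge p^{31/32+\varepsilon}$, and an asymptotic formula for the number of solutions of \eqref{waring} with $\ell=129$. If one asks only for almost all $H$, then $N$ can be as small as $(\log p)^{1+\varepsilon}$, and the exponent $1$ is best possible. The statements are Theorems \ref{main}, \ref{thmwaring} and \ref{short}.

We use one deep external result. Call $\theta\in[1/2,1)$ \emph{admissible} if no Dedekind zeta function has a zero with real part greater than $\theta$. Thus GRH says that $1/2$ is admissible. Building on OpenAI's zero-free half-plane for Dirichlet $L$-functions \cite{OAI}, Cureton and Thorner \cite[Theorem 1.1]{CT} proved the following; see also Liu \cite{Liu}.
\begin{equation}\label{qrh}
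\zeta_F(s)\ne0\quad\text{for every number field $F$ and all $s$ with }\operatorname{Re}s>\tfrac{31}{32}.
\end{equation}
These works are recent preprints. We use \eqref{qrh} as a black box, and only in Lemma \ref{pit}. All our theorems are proved for an arbitrary admissible $\theta$, whose value affects only the numerical constants. Under GRH the bound in \eqref{headline} becomes $p^{1-1/80}$ for almost all $p$, ranges of length $p^{1/2+\varepsilon}$ are allowed, and nine factorials suffice.

The proof starts from the argument of \cite[Theorem 1]{GLS2}. Shifting $n$ and expanding a high moment leads to the polynomials
\[
\pm P_{k_1}\pm\dots\pm P_{k_{2r}},\qquad\text{where}\quad P_k(X)=(X+1)(X+2)\cdots(X+k).
\]
There the number of roots modulo $p$ is bounded by the degree, which is too weak for a single sum. We show that if the shifts are well spaced, then every such polynomial, unless it is zero, is irreducible after an obvious factor is removed. The irreducible part has one root on average over $p$, and this root is exactly cancelled by the frequency $a=0$. What remains is a small average of nonnegative terms.

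Counting roots of $P_k-1$ on average over $p$ by the prime ideal theorem is the method of Klurman and Munsch \cite{KM}, who followed Banks, Luca, Shparlinski and Stichtenoth \cite{BLSS}. The principle that irreducibility and GRH together give equidistribution modulo most primes was used by Breuillard and Varj\'u \cite{BV} for the $ax+b$ Markov chain.

We also consider the classes that the factorials miss. Erd\H{o}s asked whether $2!,\dots,(p-1)!$ can be distinct modulo a prime $p>5$; see \cite{RS}. A negative answer means that $p-V(0,p-1)\ge3$. Such an answer is claimed in the preprint \cite{Abr}, which we have not verified and do not use. Klurman and Munsch showed that the mean of $p-V(0,p-1)$ over $p\le x$ is $\gg\log\log x/\log\log\log x$, and is $\gg x^{1/4}/\log x$ under GRH. They asked for a proof of the Erd\H{o}s conjecture for almost all primes. Theorem \ref{missing} gives much more:
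\[
p-V(0,p-1)\gg\frac{p^{1/128}}{\log p}
\]
for all but $O(x^{127/128})$ primes $p\le x$.

Throughout, $\theta$ is a fixed admissible number and $\eta=1-\theta$. By \eqref{qrh} we may take $\eta=1/32$. Implied constants may depend on $\theta$ and on any parameters declared to be fixed.

\section{Estimate for $S_p(a;H,N)$}

For an integer $r\ge2$, put
\[
\kappa_r=\frac{r\eta-2}{r+2}.
\]
This increases with $r$ and tends to $\eta$. Our main result is the following.

\begin{theorem}\label{main}
Fix an integer $r\ge2$ and a real number $0<\tau<1$. For all but $O(x^{1-\tau})$ primes $p\le x$, the bound
\[
\max_{p\,\nmid\,a}|S_p(a;H,N)|\ll N\Bigl(\frac{p^{1-\kappa_r+\tau}}{N}\Bigr)^{1/2r}
\]
holds simultaneously for all integers $0\le H<H+N<p$.
\end{theorem}

The proof rests on three lemmas. The first extends the classical irreducibility of $P_k-1$ (see \cite[Part VIII, Problem 121]{PS}) to sums with any number of terms. We put $P_0=1$.

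\begin{lemma}\label{irred}
Let $C\ge2$ and $m=\lceil\log_2C\rceil+4$. Let $s\ge1$, and let $0=k_0<k_1<\dots<k_s$ be integers with $k_i-k_{i-1}\ge6m$ for all $i$. Let $c_0,\dots,c_s$ be nonzero integers with $\sum|c_i|\le C$. Then
\[
R=c_0P_{k_0}+c_1P_{k_1}+\dots+c_sP_{k_s}
\]
is irreducible over $\Q$. Its roots are real numbers $-\beta_1,\dots,-\beta_{k_s}$ with $|\beta_j-j|<1/4$.
\end{lemma}

\begin{proof}
If $J$ is a finite set of integers that does not contain the integer $j$, then
\begin{equation}\label{prod}
\prod_{l\in J}\bigl(|l-j|-\tfrac14\bigr)\ge2^{|J|-4}.
\end{equation}
Indeed, at most two factors equal $3/4$, at most two equal $7/4$, and all the others exceed $2$.

Let $1\le j\le k_s$ and $|z+j|=1/4$. For $i<s$, inequality \eqref{prod} gives
\[
\Bigl|\frac{P_{k_s}(z)}{P_{k_i}(z)}\Bigr|=\prod_{k_i<l\le k_s}|z+l|\ge2^{k_s-k_i-7}\ge2^{6m-7}>C.
\]
Hence $|R(z)-c_sP_{k_s}(z)|<|c_sP_{k_s}(z)|$ on this circle. By Rouch\'e's theorem, $R$ has exactly one root $-\beta_j$ inside it, and this root is real by symmetry. This accounts for all the roots of $R$.

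Suppose that $R=G_1G_2$ with nonconstant $G_1,G_2\in\Z[X]$. Since $P_{k_i}(-j)=0$ for $i\ge1$ and $1\le j\le k_1$, we have
\begin{equation}\label{values}
G_1(-j)G_2(-j)=c_0\qquad(1\le j\le k_1).
\end{equation}
So both factors in \eqref{values} have absolute value at most $C$. If $j\le k_1$ and $-\beta_j$ is not a root of $G_i$, then \eqref{prod} gives $2^{\deg G_i-4}\le|G_i(-j)|\le C$, and so $\deg G_i\le m$.

As $\deg R>2m$, we may assume that $\deg G_1>m$. Then $-\beta_1,\dots,-\beta_{k_1}$ are all roots of $G_1$, and none is a root of $G_2$. Therefore $e=\deg G_2$ satisfies $1\le e\le m$, and
\[
g(t):=\frac{c_0}{G_2(-t)}=\gamma\prod_{l\in J}\frac1{\beta_l-t},
\]
where $\gamma\ne0$, $|J|=e$, and $\beta_l>6m$ for all $l\in J$.

By \eqref{values}, the numbers $g(1),\dots,g(m+1)$ are integers of absolute value at most $C$. Their $m$-th finite difference is an integer, and it equals $g^{(m)}(\xi)$ for some $\xi\in[1,m+1]$. By repeated use of the product rule, $g^{(m)}(\xi)/g(\xi)$ is a sum of $e(e+1)\cdots(e+m-1)\le(2m)^m$ terms. Each term is a product of $m$ numbers of the form $(\beta_l-\xi)^{-1}$, and these lie in $(0,1/(4m)]$. Also $|g(\xi)|\le|g(m+1)|\le C$ by monotonicity. Thus
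\[
0<|g^{(m)}(\xi)|\le C\,2^{-m}<1,
\]
which is a contradiction.
\end{proof}

The second lemma is a standard form of the prime ideal theorem; compare \cite{FSW}. We include the proof because uniformity in the degree is essential. Choose once and for all a smooth function $w\ge0$ that is supported in $[1/2,3]$ and equals $1$ on $[1,2]$.

\begin{lemma}\label{pit}
Let $\cO$ be a commutative ring that is a free $\Z$-module of rank $d$, with discriminant $\Delta\ne0$. Suppose that $\cO\otimes\Q$ is a product of $t$ number fields. Let $\rho_\cO(p)$ be the number of ring homomorphisms $\cO\to\F_p$. Then, for $x\ge2$,
\[
\sum_p\bigl(\rho_\cO(p)-t\bigr)\,w(p/x)\log p\ll x^\theta(d+\log|\Delta|)+d\log|\Delta|,
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $F$ be a number field of degree $d_F$ and absolute discriminant $D_F$, and let $\widetilde w$ be the Mellin transform of $w$. Then
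\[
\sum_{\mathfrak a}\Lambda_F(\mathfrak a)\,w(N\mathfrak a/x)=-\frac1{2\pi i}\int_{(2)}\frac{\zeta_F'}{\zeta_F}(s)\,\widetilde w(s)\,x^s\,ds.
\]
Move the contour to $\operatorname{Re}s=-1/2$. We cross the pole at $1$, the nontrivial zeros, and a zero of order less than $d_F$ at the origin. The quantity $\zeta_F'/\zeta_F(-1/2+iu)$ and the number of nontrivial zeros with ordinate in $[u-1,u+1]$ are both $O(\log D_F+d_F\log(|u|+2))$; see \cite[Section 5]{LO}. The function $\widetilde w$ decays rapidly in vertical strips, and every zero has real part at most $\theta$. Hence
\begin{equation}\label{explicit}
\sum_{\mathfrak a}\Lambda_F(\mathfrak a)\,w(N\mathfrak a/x)=\widetilde w(1)\,x+O\bigl(x^\theta(d_F+\log D_F)\bigr).
\end{equation}
The ideals whose norm is not a prime contribute $O(d_F\sqrt x)$ to the left side.

Write $\cO\otimes\Q=F_1\times\dots\times F_t$. Then $\sum d_{F_i}=d$, and $\prod D_{F_i}$ divides $\Delta$. If $p\nmid\Delta$, then $\cO$ is maximal at $p$, so $\rho_\cO(p)$ is the total number of prime ideals of norm $p$ in the fields $F_i$. If $p\mid\Delta$, both of these numbers are at most $d$, so such primes contribute $O(d\log|\Delta|)$. Now sum \eqref{explicit} over the $F_i$, and subtract $t$ times the same formula for $\Q$.
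\end{proof}

The third lemma is the central estimate. For $1\le K<p$ and $0\le n\le p-K$, define
\[
T_p(a,n)=\frac1K\sum_{k=0}^{K-1}\ep\bigl(a\,(n+k)!\bigr),\qquad
W_r(p,K)=\frac1p\sum_{n=0}^{p-K}\sum_{a=1}^{p-1}|T_p(a,n)|^{2r}.
\]
Note that $W_r$ is an average over $n$ but a sum over $a$. A small value of $W_r$ therefore controls every frequency at once.

\begin{lemma}\label{moment}
Let $M\ge r\ge1$ be integers, and put $L=6\lceil\log_22r\rceil+24$ and $K=ML$. If $K\le x^{1/2}$, then
\[
\sum_{x<p\le2x}W_r(p,K)\log p\ll x^\theta K^2\log K+x^2\Bigl(\frac rM\Bigr)^r,
\]
with an absolute implied constant.
\end{lemma}

\begin{proof}
Let $p\ge x/2$ be a prime, so that $p>K\ge r$. Put $I=\{0,1,\dots,p-1-K+L\}$. For $n\in I$, let
\[
U(a,n)=\frac1M\sum_{h=0}^{M-1}\ep\bigl(a\,(n+hL)!\bigr)=\frac1M\sum_{h=0}^{M-1}\ep\bigl(a\,n!\,P_{hL}(n)\bigr).
\]
Since $T_p(a,n)=L^{-1}\sum_{l=0}^{L-1}U(a,n+l)$, convexity gives
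\[
W_r(p,K)\le\frac1p\sum_{n\in I}\sum_{a=1}^{p-1}|U(a,n)|^{2r}.
\]
For $\bh\in\{0,\dots,M-1\}^{2r}$, put
\[
Q_\bh=\sum_{i=1}^rP_{h_iL}-\sum_{i=r+1}^{2r}P_{h_iL}.
\]
Expand the power and sum over $a\ne0$. As $p\nmid n!$, we obtain
\begin{equation}\label{expand}
W_r(p,K)\le\frac1{M^{2r}}\sum_{\bh}\Bigl(\#\{n\in I:\ p\mid Q_\bh(n)\}-\frac{|I|}p\Bigr).
\end{equation}

The $P_k$ have distinct degrees. So $Q_\bh=0$ only if $(h_{r+1},\dots,h_{2r})$ is a permutation of $(h_1,\dots,h_r)$. These $\bh$ contribute at most $p\,(r/M)^r$ to \eqref{expand}.

Suppose now that $Q_\bh\ne0$. Collecting terms, write $Q_\bh=\sum_{i=0}^sc_iP_{k_i}$, where $0\le k_0<\dots<k_s\le K-L$ are multiples of $L$ and the $c_i$ are nonzero. Then $|c_i|\le r$ and $\sum|c_i|\le2r$. Also $\sum c_i=0$, so $s\ge1$. We have
\[
Q_\bh(X)=P_{k_0}(X)\,R_\bh(X+k_0),\qquad R_\bh=\sum_{i=0}^sc_iP_{k_i-k_0},
\]
and $R_\bh$ is irreducible by Lemma \ref{irred} with $C=2r$. For $n\in I$ we have $n+k_0<p$, so $p\nmid P_{k_0}(n)$. The count in \eqref{expand} is therefore at most the number $\rho_\bh(p)$ of roots of $R_\bh$ modulo $p$. Since $|I|\ge p-K$, we arrive at
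\begin{equation}\label{key}
0\le W_r(p,K)\le\frac1{M^{2r}}\sum_{\bh:\,Q_\bh\ne0}\bigl(\rho_\bh(p)-1\bigr)+\frac Kp+p\Bigl(\frac rM\Bigr)^r.
\end{equation}

Let $d=\deg R_\bh<K$. The polynomial $G(X)=c_s^{d-1}R_\bh(X/c_s)$ is monic, irreducible and has integer coefficients. It has $\rho_\bh(p)$ roots modulo $p$, because $p\nmid c_s$. By Lemma \ref{irred}, its complex roots have absolute value at most $K^2$. So its discriminant satisfies $\log|\Delta|\ll K^2\log K$. Apply Lemma \ref{pit} to $\cO=\Z[X]/(G)$, for which $t=1$. As $d<K\le x^\theta$, we get
\[
\sum_p\bigl(\rho_\bh(p)-1\bigr)\,w(p/x)\log p\ll x^\theta K^2\log K,
\]
uniformly in $\bh$. Multiply \eqref{key} by $w(p/x)\log p$ and sum over $p$. Since $W_r(p,K)\ge0$, we may then discard the primes outside $(x,2x]$ on the left, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By dyadic decomposition, it suffices to treat $x<p\le2x$ with $x$ large. Take $M=\lfloor x^{(2-\theta)/(r+2)}\rfloor$ in Lemma \ref{moment}. The exponent is at most $3/8$, so $K\le x^{1/2}$. Both $x^\theta K^2$ and $x^2M^{-r}$ have order $x^{1-\kappa_r}$. Hence
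\begin{equation}\label{Wbound}
\sum_{x<p\le2x}W_r(p,K)\ll x^{1-\kappa_r}.
\end{equation}

Consider the sum of $T_p(a,n)$ over $H<n\le H+N-K+1$, which is empty if $N<K$. It contains each term of $S_p(a;H,N)$ with a weight in $[0,1]$, and the total missing weight is less than $K$. Therefore
\begin{equation}\label{shift}
|S_p(a;H,N)|\le K+\sum_{H<n\le H+N-K+1}|T_p(a,n)|.
\end{equation}
By H\"older's inequality, for $p\nmid a$,
\[
|S_p(a;H,N)|\le K+N^{1-1/2r}\bigl(p\,W_r(p,K)\bigr)^{1/2r}.
\]
By \eqref{Wbound}, we have $W_r(p,K)\le x^{\tau-\kappa_r}$ for all but $O(x^{1-\tau})$ of the primes in question. For the remaining primes we get the stated bound with an extra term $K$. If $N\le p^{1-\kappa_r+\tau}$, the theorem is trivial. Otherwise the stated bound is at least $p^{1-\kappa_r+\tau}\ge p^{1/2}\ge K$, and the extra term is absorbed.
\end{proof}

\begin{corollary}\label{cor}
The bound \eqref{headline} holds for all but $O(x^{399/400})$ primes $p\le x$. Moreover, for each fixed $0<\varepsilon<\eta$ there is $\delta>0$ with the following properties.
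\begin{enumerate}
\item[(i)] For all but $O(x^{1-\delta})$ primes $p\le x$, and all $0\le H<H+N<p$ with $N\ge p^{\theta+\varepsilon}$, we have $\max_{p\,\nmid\,a}|S_p(a;H,N)|\le Np^{-\delta}$ and
\[
\#\bigl\{H<n\le H+N:\ u\le\{n!/p\}<v\bigr\}=(v-u)N+O(Np^{-\delta}),
\]
uniformly for $0\le u<v\le1$.
\item[(ii)] For all but $O(x^{\theta+\varepsilon})$ primes $p\le x$, we have
\[
\max_{p\,\nmid\,a}|S_p(a;0,p-1)|\le p^{1-\delta}.
\]
\end{enumerate}
\end{corollary}

\begin{proof}
For \eqref{headline}, take $\eta=1/32$, $r=128$ and $\tau=1/400$. Then $\kappa_r=1/65$ and $(\kappa_r-\tau)/2r>1/20000$.

For (i), take $\tau=\varepsilon/4$ and choose $r$ with $\kappa_r\ge\eta-\varepsilon/4$. Theorem \ref{main} gives $S_p(a;H,N)\ll Np^{-\varepsilon/4r}$. The counting statement follows from the Erd\H{o}s--Tur\'an inequality, which loses a factor $\log p$.

For (ii), take $\tau=\eta-\varepsilon$ and choose $r$ with $\kappa_r>\tau$.
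\end{proof}

\begin{remark}
Under GRH we have $\eta=1/2$ and $\kappa_9/18=5/396>1/80$. This gives the exponent $1-1/80$ mentioned in the introduction. The range $N\ge p^{1/2+\varepsilon}$ in (i) is then the same as the range obtained for multiplicative characters in \cite{GLS1}.
\end{remark}

\section{Sums of factorials and very short intervals}

We first apply the moment bound to the congruence \eqref{waring}.

\begin{theorem}\label{thmwaring}
Fix an integer $\ell\ge2\lceil2/\eta\rceil+1$. There is $\delta>0$ such that, for all but $O(x^{1-\delta})$ primes $p\le x$ and every integer $\lambda$, the congruence \eqref{waring} has
\[
p^{\ell-1}\bigl(1+O(p^{-\delta})\bigr)
\]
solutions with $1\le n_1,\dots,n_\ell\le p-1$. In particular one may take $\ell=129$, and under GRH one may take $\ell=9$.
\end{theorem}

\begin{proof}
Put $B_j(p)=\sum_{a=1}^{p-1}|S_p(a;0,p-1)/p|^j$. By orthogonality, the number of solutions differs from $(p-1)^\ell/p$ by at most $p^{\ell-1}B_\ell(p)$.

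Let $x<p\le2x$, fix $r\ge2$, and choose $K$ as in the proof of Theorem \ref{main}. Inequality \eqref{shift} and H\"older's inequality give
\[
B_{2r}(p)\ll W_r(p,K)+p\,(K/p)^{2r}\ll W_r(p,K)+x^{-1}.
\]
By \eqref{Wbound}, it follows that $\sum_{x<p\le2x}B_{2r}(p)\ll x^{1-\kappa_r}$.

Use this for $r=r_0$ and $r=r_0+1$, where $r_0=\lceil2/\eta\rceil$. We have $\kappa_{r_0}\ge0$ and $\kappa_{r_0+1}>0$, so $\delta=(\kappa_{r_0}+\kappa_{r_0+1})/4$ is positive. The Cauchy--Schwarz inequality over the pairs $(p,a)$ gives
\[
\sum_{x<p\le2x}B_\ell(p)\le\sum_{x<p\le2x}B_{2r_0+1}(p)\ll x^{1-2\delta}.
\]
Hence $B_\ell(p)\le x^{-\delta}$ for all but $O(x^{1-\delta})$ of these primes. Summing over dyadic ranges completes the proof.
\end{proof}

\begin{remark}
If $\max_{p\,\nmid\,a}|S_p(a;0,N)|\le Np^{-\delta}$, then \eqref{waring} is soluble with $n_i\le N$ for every $\ell>1/\delta$, by orthogonality. So Corollary \ref{cor} shows that $O_\varepsilon(1)$ factorials suffice for all but $O(x^{\theta+\varepsilon})$ primes $p\le x$. It also shows that, for almost all $p$, every class is a sum of $O_\varepsilon(1)$ factorials of integers up to $p^{\theta+\varepsilon}$.
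\end{remark}

Lemma \ref{moment} is uniform in $r$, and the spacing $L$ is only logarithmic in $r$. This lets us treat almost all intervals of nearly logarithmic length.

\begin{theorem}\label{short}
Let $x$ be large and let $N$ be an integer with $\log x\log\log x\le N\le x^{\eta/4}$. For all but $O(x^{2-\eta/4})$ pairs $(p,H)$ with $x<p\le2x$ and $0\le H<p-N$, we have
\[
\max_{p\,\nmid\,a}|S_p(a;H,N)|\ll N\Bigl(\frac{\log x\log\log x}{N}\Bigr)^{\eta/40}.
\]
\end{theorem}

\begin{proof}
Put $\psi=N/(\log x\log\log x)$. We may assume that $\psi$ exceeds a large absolute constant. Take $r=\lceil4\log x/\log\psi\rceil$, so that
\[
r\le\frac{5\log x}{\log\psi}\le\log x.
\]
Let $L\ll\log\log x$ be as in Lemma \ref{moment}, and put $M=\lfloor N/L\rfloor$ and $K=ML$. Then $M/r\gg\psi$. Hence $M/r\ge\psi^{1/2}$ and $(r/M)^r\le\psi^{-r/2}\le x^{-2}$. Lemma \ref{moment} now gives
\[
\sum_{x<p\le2x}\ \sum_{n=0}^{p-K}\ \max_{p\,\nmid\,a}|T_p(a,n)|^{2r}\le\sum_{x<p\le2x}p\,W_r(p,K)\ll x^{2-\eta/2}.
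\]
So for all but $O(x^{2-\eta/4})$ pairs $(p,n)$ we have
\[
\max_{p\,\nmid\,a}|T_p(a,n)|\le x^{-\eta/8r}\le\psi^{-\eta/40}.
\]
Finally, $S_p(a;H,N)=K\,T_p(a,H+1)+O(L)$, and $L\ll N/\psi$.
\end{proof}

\begin{remark}
The lower limit for $N$ is sharp up to the factor $\log\log x$. Suppose that $6^N<p$, and take any $H$. By Dirichlet's approximation theorem, there is $1\le a\le6^N$ such that $a\,n!/p$ is within $1/6$ of an integer for all $H<n\le H+N$. Then $|S_p(a;H,N)|\ge N/2$.
\end{remark}

\section{Upper bound for $V(0,p-1)$ for almost all primes}

We turn to the classes that the factorials miss.

\begin{theorem}\label{missing}
For all but $O(x^{1-\eta/4})$ primes $p\le x$, we have
\[
p-V(0,p-1)\gg\frac{p^{\eta/4}}{\log p}.
\]
\end{theorem}

As in \cite{BLSS,KM}, we use the roots of $f_k=P_k-1$. For $k\ge30$, Lemma \ref{irred} shows that $f_k$ is irreducible, and that its roots have absolute value less than $k+1$. To pass from an average to almost all primes we need a second moment, and hence some information about the Galois group.

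\begin{lemma}\label{twotrans}
Let $k\ge30$ be a prime with $k\equiv3\pmod7$. Then the Galois group of $f_k$ over $\Q$ is doubly transitive.
\end{lemma}

\begin{proof}
Write $k=2m+1$, so that $m\equiv1\pmod7$. We have
\[
f_k\equiv X^m(X+1)^{m+1}+1\pmod2.
\]
This reduction has no root in $\F_2$. Its derivative is a product of powers of $X$ and $X+1$, because exactly one of $m$ and $m+1$ is odd. So the reduction is separable.

Let $\xi\in\F_8$ be a root of the irreducible cubic $X(X+1)^2+1=X^3+X+1$. Since $7\mid m-1$, we have $(\xi(\xi+1))^{m-1}=1$, and hence $f_k(\xi)=0$. By Dedekind's theorem, the Galois group contains a permutation that has no fixed point and has a cycle of length $3$.

By Burnside's theorem \cite[Section 3.5]{DM}, a transitive group of prime degree $k$ is either doubly transitive or a group of affine maps of $\F_k$. An affine map without fixed points is a $k$-cycle, so the second case is excluded.
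\end{proof}

\begin{proof}[Proof of Theorem \ref{missing}]
Again it suffices to treat $x<p\le2x$ with $x$ large. Put $K=x^{\eta/4}\le x^{1/8}$. Let $\cK$ be the set of primes $k\equiv3\pmod7$ in $(K/2,K]$, so that $|\cK|\asymp K/\log K$. Let $\rho_k(p)$ be the number of roots of $f_k$ modulo $p$, and put $Z(p)=\sum_{k\in\cK}\rho_k(p)$.

We first compare $Z(p)$ with $p-V(0,p-1)$. Since $0!=1!$, the latter is the number of $m\in[0,p-1]$ such that $m!\equiv n!$ for some $0\le n<m$. Let $n\in[0,p-1]$ be a root of $f_k$ modulo $p$. None of $n+1,\dots,n+k$ is divisible by $p$. So $m=n+k$ is less than $p$, and $m!\equiv n!\pmod p$.

Suppose that two pairs $(k,n)\ne(k',n')$ give the same $m$. Then $k\ne k'$, and $p$ divides the resultant of $f_k(X-k)$ and $f_{k'}(X-k')$. This resultant is a nonzero integer, and the logarithm of its absolute value is $O(K^2\log K)$. Therefore
\begin{equation}\label{VZ}
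p-V(0,p-1)\ge Z(p)
\end{equation}
for all but $O(K^4)=O(x^{1/2})$ primes $p\in(x,2x]$.

Next, for $k,k'\in\cK$, consider the ring
\[
\cO=\Z[X,Y]/\bigl(f_k(X),f_{k'}(Y)\bigr).
\]
It has rank $kk'\le K^2$, and $\rho_\cO(p)=\rho_k(p)\rho_{k'}(p)$. Its discriminant is $\operatorname{disc}(f_k)^{k'}\operatorname{disc}(f_{k'})^k$, so $\log|\Delta|\ll K^3\log K$. If $k\ne k'$, the degrees are coprime and $\cO\otimes\Q$ is a field, so $t=1$. If $k=k'$, then $t=2$ by Lemma \ref{twotrans}. Write
\[
(\rho_k-1)(\rho_{k'}-1)=(t-1)+(\rho_k\rho_{k'}-t)-(\rho_k-1)-(\rho_{k'}-1).
\]
Apply Lemma \ref{pit} to each of the last three terms, and sum over $k$ and $k'$. This gives
\[
\sum_p\bigl(Z(p)-|\cK|\bigr)^2\,w(p/x)\log p\ll x\,|\cK|+|\cK|^2x^\theta K^3\log K.
\]
So the number of primes $p\in(x,2x]$ with $Z(p)<|\cK|/2$ is
\[
\ll\frac1{\log x}\Bigl(\frac x{|\cK|}+x^\theta K^3\log K\Bigr)\ll x^{1-\eta/4}.
\]
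Together with \eqref{VZ}, this proves the theorem.
\end{proof}

\begin{remark}
The qualitative statement does not need \eqref{qrh}. Keep $K$ fixed, and use Landau's prime ideal theorem in place of Lemma \ref{pit}. The mean of $(Z(p)-|\cK|)^2$ over the primes is then $|\cK|$. So the primes with $p-V(0,p-1)<|\cK|/2$ have upper density at most $4/|\cK|$. Letting $K\to\infty$ proves the Erd\H{o}s conjecture for almost all primes. In \cite[Section 4]{KM} it was proposed to deduce this from a conjecture on the splitting fields of the $f_k$. That conjecture is not needed.
\end{remark}

\section{Concluding remarks. Individual primes}

Our results say nothing about a given prime, and the two problems of \cite{GLS2} remain open in that form. Inequality \eqref{key} shows what is missing, since it holds for every $p>K$. Take $M=\lceil p^{2/r}\rceil$ with $r\ge3$ fixed. Suppose that the polynomials $R_\bh$ have at most $1+o(1)$ roots modulo $p$ on average over $\bh$. Then \eqref{key} and \eqref{shift} give $S_p(a;0,p-1)=o(p)$ for all $a\not\equiv0$. Our method bounds this average only after summing over $p$. Even under GRH it leaves a possible exceptional set of about $x^{1/2}$ primes.

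The conjecture $V(0,p-1)\sim(1-1/e)p$ also remains open. Corollary \ref{cor} gives the expected number of factorials in intervals of length $p^{1-\delta'}$, for any fixed $\delta'<\delta$, but it does not detect single residue classes.

\end{document}
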